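\documentclass[twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{chngcntr}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Yt}{\tilde{Y}}
\newcommand{\Gt}{\tilde{\Gamma}}
\newcommand{\Dt}{\tilde{\Delta}}
\newcommand{\yt}{\tilde{y}}
\DeclareMathOperator{\Pic}{Pic}

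\begin{document}

\title[Rigidity of homology planes]{Homology planes of log general type have no moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex surface of log general type with the integral homology
of a point, for instance a contractible one, does not move in a nontrivial family. This
is the geometric form of the Flenner--Zaidenberg rigidity conjecture for integral
homology planes. As a consequence, there are only finitely many such surfaces of each
volume, and all of them are defined over number fields. The proof shows that their
stable limits are normal and have no vanishing cycles, and then appeals to the
positivity of the relative log canonical class in families with maximal variation.
\end{abstract}


\maketitle

\section{Introduction}

\subsection{Homology planes}

A \emph{homology plane} is a smooth complex quasi-projective surface $U$ with the
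integral homology of a point. Apart from $\CC^2$, the first example was Ramanujam's
contractible surface \cite{Ramanujam}. It is of log general type: for a smooth
completion $X$ with simple normal crossing (snc) boundary $D$, the divisor $K_X + D$ is
big. Homology planes of smaller log Kodaira dimension have been classified \cite{GM},
and those of log Kodaira dimension one can have moduli \cite{FZ}. No classification is
known for log general type. We show that in this case there are no moduli.

\begin{intro-theorem}\label{thm:rigid}
Let $(\cX, \cD) \to T$ be a projective family of surfaces with snc boundary, log smooth
over a smooth connected variety $T$, and put $U_t = X_t \setminus D_t$. If one of the
surfaces $U_t$ is a homology plane of log general type, then all the $U_t$ are
isomorphic.
\end{intro-theorem}

Together with Alexeev's boundedness theorem, this leads to a finiteness statement. The
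\emph{volume} of $U$ is the volume of $K_X + D$; it does not depend on the completion.

\begin{intro-corollary}\label{cor:finite}
Homology planes of log general type have the following properties:
\begin{enumerate}[label=(\roman*)]
\item Up to isomorphism, only finitely many of them have a given volume, or an snc
boundary with a given weighted dual graph.
\item Each of them is defined over a number field.
\item The versal deformation space of the minimal snc completion $(X,D)$ is
zero-dimensional.
\end{enumerate}
\end{intro-corollary}

We prove both results for the somewhat larger class of smooth surfaces $U$ of log general
type that satisfy
\begin{equation}\label{eq:H}
	\tilde{H}_{\ast}(U, \ZZ/2) = 0 \quad \text{and} \quad \omega_U \simeq \shO_U.
\end{equation}

\subsection{Previous results}

The deformation theory of acyclic surfaces was developed by Flenner and Zaidenberg
\cite{FZ}. Their conjecture (see also \cite{Zaidenberg}) is that every $\QQ$-acyclic
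surface of log general type is rigid and unobstructed. In its strong form, it says that
\[
	H^1 \bigl( X, T_X(-\log D) \bigr) = H^2 \bigl( X, T_X(-\log D) \bigr) = 0
\]
for the minimal snc completion. The evidence comes from explicit constructions, such as
those of tom Dieck and Petrie \cite{tDP}, which start from arrangements of plane curves.
The most general result that we know of is due to Pe\l{}ka \cite{Pelka}. He classified
the $\QQ$-acyclic surfaces of log general type that satisfy Palka's negativity conjecture
$\kappa(K_X + \frac{1}{2} D) = -\infty$ \cite{Palka}, and verified the rigidity
conjecture for them.

Theorem~\ref{thm:rigid} is unconditional and does not rely on any classification. It
settles the geometric part of the conjecture, namely the absence of nontrivial families,
for all integral homology planes. It does not give the strong form: we do not show that
the versal deformation space is reduced, nor that $H^2$ vanishes. We also make no claim
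about $\QQ$-acyclic surfaces for which \eqref{eq:H} fails.

\subsection{Stable limits}

Theorem~\ref{thm:rigid} is deduced from a result about degenerations. By a \emph{stable
family} over a smooth projective curve $C$, we mean a flat projective morphism
$f \colon (\cY, \Delta) \to C$, with $\cY$ normal and $\Delta$ reduced, such that
$(\cY, \Delta + Y_b)$ is log canonical for every $b \in C$, and such that
\[
	L = K_{\cY/C} + \Delta
\]
is $f$-ample. In general, the special fibers of such a family are reducible and have
complicated singularities. In our setting, they are very close to the general fiber.

\begin{intro-theorem}\label{thm:limits}
Let $f \colon (\cY, \Delta) \to C$ be a stable family whose general fiber is the log
canonical model of a surface of log general type satisfying \eqref{eq:H}. Then every
fiber $Y_b$ is irreducible and has only quotient singularities, and all Milnor fibers of
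$f$ are $\QQ$-acyclic.
\end{intro-theorem}

\subsection{Outline of the proof}

The argument has five steps.

\begin{enumerate}
\item On a dlt model of the family, the Euler characteristic $\chi(U) = 1$ is a sum of
nonnegative contributions from the components of a special fiber. By the logarithmic
Bogomolov--Miyaoka--Yau inequality, a component of log general type contributes at least
$1$. Thus $Y_b$ is irreducible, and the Euler characteristics of all Milnor fibers are
determined.
\item The volume form of $U$ is exact. This excludes triple points away from the
boundary, because the form would have a nonzero period on the vanishing torus.
\item The intersection form of the boundary is nondegenerate modulo $2$. This prevents
the special points on a boundary curve from colliding.
\item By the first three steps, a double curve on $Y_b$ would give rise to a connected
\'etale double cover of $U$. Hence $Y_b$ is normal, and Theorem~\ref{thm:limits}
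follows.
\item The boundary curves, with their special points, now form constant families. Since
the log canonical class of the general fiber is supported on the boundary, we get
$L^3 = 0$. A family with maximal variation has $L^3 > 0$.
\end{enumerate}

\subsection{What is new}

Several of these ideas have well-known precedents. Miyanishi and Tsunoda \cite{MT} used
the Bogomolov--Miyaoka--Yau inequality to show that a homology plane of log general type
contains no affine lines. Counting Milnor numbers in order to control degenerations goes
back to the work of Manetti \cite{Manetti} and Hacking--Prokhorov \cite{HP} on $\PP^2$.
The vanishing torus at a triple point is due to Clemens \cite{Clemens}. The principle
that maximal variation forces positivity is due to Viehweg and Koll\'ar, and we use it in
the form given by Kov\'acs--Patakfalvi \cite{KP} and Patakfalvi--Xu \cite{PX}.

Our contribution is to treat rigidity as a global question about complete curves in the
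moduli space of stable pairs, in place of a computation of cohomology groups. The main
technical point is that non-normal limits can be ruled out altogether.

\section{Log canonical models of homology planes}

\subsection{Background on log surfaces}\label{scn:background}

We follow \cite{KM, Kollar-sing} for the terminology of the minimal model program, and
write $\chi$ for the topological Euler characteristic. A \emph{log surface} is a log
canonical pair $(S,B)$, where $S$ is a normal projective surface and $B$ a reduced
divisor. We denote by $S^{\circ} \subseteq S \setminus B$ the open set where the pair is
klt. If the pair is dlt, then $S^{\circ} = S \setminus B$.

\begin{theorem}[\cite{KNS, Langer}]\label{thm:BMY}
If $(S,B)$ is a log surface with $K_S + B$ nef, then
\[
	0 \leq (K_S + B)^2 \leq 3 \chi(S^{\circ}).
\]
\end{theorem}

The cited inequality has the orbifold Euler number on the right. That number is at most
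$\chi(S^{\circ})$, because a quotient singularity with local group $G$ is counted with
weight $1/|G|$, and a point outside $S^{\circ}$ with weight $0$.

We also need the local classification of log surfaces \cite[\S3.3]{Kollar-sing}. At a
point of $B$, the surface $S$ has at worst a quotient singularity, and there are three
possibilities:
\begin{enumerate}[label=(\alph*)]
\item The pair is plt, and is a quotient of $(\CC^2, \{x = 0\})$ by a cyclic group of
order $m \geq 1$. The Cartier index of $K_S + B$ is $m$, and the different on $B$ has
coefficient $1 - 1/m$.
\item The curve $B$ has a node. The different has coefficient $1$ on both branches.
\item The curve $B$ is smooth, and the point is of dihedral type. On the minimal
resolution, the preimage of $B$ contains two $(-2)$-curves that both meet the same
component once, and meet no other component.
\end{enumerate}
In particular, $B$ has at most two branches at any point.

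\subsection{Euler characteristics of contracted curves}

The following two lemmas will be used to show that certain local contributions to an
Euler characteristic are nonnegative.

\begin{lemma}\label{lem:contract}
Let $(S,B)$ be a dlt log surface. Let $F \subseteq S$ be a connected curve with negative
definite intersection matrix, none of whose components lies in $B$. If $K_S + B$ has
degree $\leq 0$ on every component of $F$, then $\chi(F \setminus B) \geq 1$.
\end{lemma}

\begin{proof}
Let $h$ be the contraction of $F$, which exists as a morphism of algebraic spaces. For
small $\varepsilon > 0$, the pair $(S, (1-\varepsilon)B)$ is klt, and
\[
	-\bigl( K_S + (1-\varepsilon) B \bigr) = -(K_S + B) + \varepsilon B
\]
is $h$-nef. Relative vanishing gives $R^1 h_{\ast} \shO_S = 0$. Therefore
$H^1(F, \shO_F) = 0$, and so $\chi(F) \geq 2$. By the connectedness theorem
\cite[Theorem~5.48]{KM}, the finite set $F \cap B$ has at most one point.
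\end{proof}

\begin{lemma}\label{lem:fibers}
Let $(S,B)$ be a dlt log surface, and let $g \colon S \to S'$ be a morphism such that
$K_S + B$ is the pullback of an ample $\QQ$-divisor. Then
$\chi \bigl( g^{-1}(s) \setminus B \bigr) \geq 0$ for every $s \in S'$.
\end{lemma}

\begin{proof}
By Stein factorization, we may assume that $g$ is surjective with connected fibers. If
$S'$ is a point, the assertion is part of Theorem~\ref{thm:BMY}. Otherwise, we may assume
that $g^{-1}(s)$ is a curve. Discard its components that lie in $B$, and let $F$ be a
connected component of what remains. It suffices to show that
$\chi(F \setminus B) \geq 0$.

If $F$ is negative definite, this follows from Lemma~\ref{lem:contract}. If not, then
$S'$ is a curve and $F$ is the entire fiber. For a general fiber $G$, we have
$b_1(F) \leq b_1(G)$, hence $\chi(F) \geq \chi(G)$. Every point of $F \cap B$ lies on a
horizontal component of $B$, and so $\#(F \cap B) \leq \#(G \cap B)$. Consequently,
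\[
	\chi(F \setminus B) \geq \chi(G \setminus B) = -(K_S + B) \cdot G = 0. \qedhere
\]
\end{proof}

\subsection{The log canonical model}\label{scn:model}

Let $U$ be a smooth surface with $\tilde{H}_{\ast}(U, \ZZ/2) = 0$, and let $(X,D)$ be any
snc completion. The surface $U$ is also $\QQ$-acyclic. With coefficients in either
$\ZZ/2$ or $\QQ$, we have $H^i(X,D) \simeq H_{4-i}(U) = 0$ for $i \leq 3$. It follows
that $H^1(X) = H^3(X) = 0$, that $D$ is a tree of smooth rational curves, and that the
components of $D$ form a basis of $H_2(X)$. In particular, $q(X) = p_g(X) = 0$, and every
curve in $X$ meets $D$.

We also see that $\Pic(X) = H^2(X, \ZZ)$, so that $\Pic(U)$ injects into $H^2(U, \ZZ)$.
Therefore homology planes satisfy \eqref{eq:H}, and in a log smooth family over a
connected base, \eqref{eq:H} holds for all fibers once it holds for one.

\begin{proposition}\label{prop:model}
Let $U$ be a surface of log general type satisfying \eqref{eq:H}, and let $(Y,B)$ be the
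log canonical model of $(X,D)$.
\begin{enumerate}[label=(\roman*)]
\item The morphism $X \to Y$ induces an isomorphism $U \simeq Y \setminus B$.
\item The curve $B$ is connected and reducible, and its components are smooth rational
curves.
\item On a component $B_i$, define $\Theta_i$ as the different, so that
$(K_Y + B)|_{B_i} = K_{B_i} + \Theta_i$. Then $\Theta_i$ is supported on at least three
points, and the coefficients at any two of them have sum $> 1$. The coefficient is $1$
exactly at the points where $B_i$ meets another component.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is essentially the argument of \cite{MT}. Factor $X \to Y$ into the steps of the
minimal model program, followed by the morphism from the minimal model to $Y$. At each
stage the boundary is connected, meets every curve, and is not contracted completely,
since its components span the N\'eron--Severi space. Thus every contracted curve is mapped
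into the new boundary. Contracting boundary curves does not change the complement of the
boundary. If any other curve is contracted, then by Lemma~\ref{lem:contract} the Euler
characteristic of the complement drops. It starts out as $\chi(U) = 1$, and it is still
positive at the end by Theorem~\ref{thm:BMY}. Hence only boundary curves are contracted.

It follows that any log resolution of $(Y,B)$ that is an isomorphism over $U$ is an snc
completion of $U$. Its boundary is a tree of rational curves, so $B$ is connected and its
components are smooth and rational. This boundary cannot contain two $(-2)$-curves
$E_1, E_2$ that meet the same component and no other: the class $E_1 + E_2$ would be a
nonzero element in the kernel of the intersection form on $H_2$ with coefficients in
$\ZZ/2$. Therefore case (c) of \S\ref{scn:background} does not occur, and each $B_i$
contains at most one point of type (a) with $m = 2$. As $\frac12 + \frac23 > 1$ and
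$\deg \Theta_i > 2$, we obtain (iii).

Finally, suppose that $B$ is irreducible. A generator $\Omega$ of $\omega_U$, viewed as a
rational section of $K_Y + B$, has divisor $aB$ for some integer $a$, and $a \geq 1$ by
ampleness. Then $\Omega$ is a regular section of $\omega_Y$. Since $Y$ has quotient
singularities, this contradicts $p_g(X) = 0$.
\end{proof}

The \emph{minimal snc completion} of $U$ is the minimal resolution of $Y$, together with
the reduced preimage of $B$.

\section{Stable limits}\label{chap:limits}

\subsection{Set-up}\label{scn:setup}

Throughout this chapter, $f \colon (\cY, \Delta) \to C$ is a stable family as in
Theorem~\ref{thm:limits}. The letter $t$ denotes a general point of $C$, and
$U_t = Y_t \setminus \Delta_t$. Stable families are preserved by finite base change, and
a stable family is determined by its generic fiber \cite[Chapter~2]{Kollar-fam}. The
conclusions of Theorem~\ref{thm:limits} can be checked after a finite base change, so we
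make the following two assumptions.

First, each component $\Delta_i$ of $\Delta$ has irreducible general fiber, and the
points in the support of the different on that fiber are rational over $\CC(C)$.

Second, the family has a semistable log resolution that is an isomorphism over $U_t$.
Running the minimal model program over $C$ on this resolution, we obtain a birational
morphism
\[
	\pi \colon (\cZ, \Delta') \to (\cY, \Delta), \qquad K_{\cZ/C} + \Delta' = \pi^{\ast} L.
\]
Here $\cZ$ is $\QQ$-factorial, every fiber $Z_b$ is reduced, and $(\cZ, \Delta' + Z_b)$
is dlt. Moreover, $\pi(\Delta') = \Delta$, and $\pi$ induces an isomorphism
$Z_t \setminus \Delta' \simeq U_t$.

Now fix a point $b \in C$. Let $Z_j$ be the components of $Z_b$, and let
$B_j \subseteq Z_j$ be the reduced intersection of $Z_j$ with the other components of
$\Delta' + Z_b$. Outside $B_j$, the normal surface $Z_j$ is a Cartier divisor in $\cZ$,
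and so the different has no other components. Thus $(Z_j, B_j)$ is a dlt log surface, and
\[
	K_{Z_j} + B_j = \pi^{\ast} L |_{Z_j}.
\]

The fiber $(Y_b, \Delta_b)$ is semi-log canonical. Let $\Gamma \subseteq Y_b$ be its
non-normal locus, which is empty or a curve, and let $\nu \colon \Yt \to Y_b$ be the
normalization. We write $\Gt \subseteq \Yt$ for the conductor, and $\Dt$ for the strict
transform of $\Delta_b$. The pair $(\Yt, \Gt + \Dt)$ is log canonical, and its log
canonical class is the ample class $\nu^{\ast} L$. Its klt locus maps isomorphically to an
open subset $Y_b^{\circ} \subseteq Y_b$. At the generic points of $\Delta_b$, both $\cY$
and $\Delta$ are smooth over $C$.

\subsection{Euler characteristics of Milnor fibers}

For $y \in Y_b$, let $M_y$ be the Milnor fiber of $f$ at $y$, and define
\[
	\varphi(y) = \chi(M_y) - \chi(M_y \cap \Delta).
\]
Define a function $\varphi'$ on $Z_b$ in the same way, using $(\cZ, \Delta')$. These are
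the constructible functions attached to the nearby cycles of the constant sheaf on the
complement of the boundary, extended by zero. Since nearby cycles commute with proper
direct images,
\begin{equation}\label{eq:integral}
	\varphi(y) = \int_{\pi^{-1}(y)} \varphi' \, d\chi
	\qquad \text{and} \qquad
	\int_{Y_b} \varphi \, d\chi = \int_{Z_b} \varphi' \, d\chi = \chi(U_t) = 1.
\end{equation}
We shall repeatedly use the theorem of Greuel and Steenbrink \cite{GS}: the Milnor fiber
$M$ of a smoothing of a normal surface singularity has $b_1(M) = 0$. As $M$ is Stein, it
follows that $\chi(M) = 1 + b_2(M) \geq 1$.

\begin{lemma}\label{lem:dlt}
The function $\varphi' - \sum_j \one_{Z_j \setminus B_j}$ is nonnegative and has finite
support.
\end{lemma}

\begin{proof}
At a point $z \in Z_j \setminus B_j$, we have $\varphi'(z) \geq 1$ by the theorem of
Greuel and Steenbrink, with equality if $Z_j$ is smooth at $z$. It remains to show that
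$\varphi'(z) = 0$ if $z$ lies on at least two components of $\Delta' + Z_b$.

Suppose first that $(\cZ, \Delta' + Z_b)$ is snc at $z$; by the dlt property, this is the
case whenever three components meet there. If only one of the components through $z$ is
vertical, the Milnor fiber and its intersection with $\Delta'$ are both contractible.
Otherwise both have Euler characteristic $0$. In either case $\varphi'(z) = 0$.

Now suppose that exactly two components $E_1, E_2$ pass through $z$. Near $z$, take the
Galois cover, \'etale in codimension one, on which both become Cartier. The covering
threefold is klt, hence Cohen--Macaulay, and the cover is \'etale over the generic point
of $E_1 \cap E_2$. So the preimages of $E_1$ and $E_2$ intersect in a reduced curve,
whose components are log canonical centers. There is no zero-dimensional log canonical
center over $z$. Since intersections of log canonical centers are unions of such centers,
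and minimal centers are normal \cite[Theorem~4.41]{Kollar-sing}, this curve is smooth. It
is cut out by two equations, and so the covering pair is snc. The Galois group preserves
each of the two divisors. It therefore acts trivially on the cohomology of the Milnor
fiber, and on that of its intersection with the boundary. Taking invariants, we get
$\varphi'(z) = 0$ from the snc case.
\end{proof}

\begin{proposition}\label{prop:euler}
The fiber $Y_b$ is irreducible, and $\varphi = \one_{Y_b^{\circ}}$.
\end{proposition}

\begin{proof}
By \eqref{eq:integral} and Lemma~\ref{lem:dlt}, we have
$\sum_j \chi(Z_j \setminus B_j) \leq 1$. According to Theorem~\ref{thm:BMY}, every term is
nonnegative, and the terms for which $K_{Z_j} + B_j$ is big are positive. The latter
correspond to the components of $Y_b$, so there is only one component.

Lemma~\ref{lem:dlt} and Lemma~\ref{lem:fibers} show that, for every $y \in Y_b$,
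\[
	\varphi(y) \geq \sum_j \chi \bigl( \pi^{-1}(y) \cap (Z_j \setminus B_j) \bigr) \geq 0.
\]
On $Y_b^{\circ}$ we have $\varphi \geq 1$, with equality at the smooth points. At a
general point of $\Delta_b$, we have $\varphi = 1 - 1 = 0$. At a general point of
$\Gamma$, the Milnor fiber is homotopy equivalent to a circle, and again $\varphi = 0$.
Thus $\varphi - \one_{Y_b^{\circ}}$ is nonnegative and has finite support. The sum of its
values is $1 - \chi(Y_b^{\circ})$, which is $\leq 0$ by Theorem~\ref{thm:BMY} for the pair
$(\Yt, \Gt + \Dt)$. Hence all its values are zero.
\end{proof}

\subsection{The volume form}

Since $\omega_{U_t}$ is trivial, there is a rational relative $2$-form $\Omega$ on $\cY$
that generates $\omega_{U_t}$ for general $t$. All fibers of $f$ are reduced and
irreducible, so the divisor of $\Omega$ gives a linear equivalence of Weil divisors
\begin{equation}\label{eq:divisor}
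	L \sim \sum_i a_i \Delta_i + f^{\ast} A,
\end{equation}
for certain integers $a_i$ and a divisor $A$ on $C$. After multiplying $\Omega$ by a
rational function on $C$, we may assume that $b$ is not in the support of $A$. Then $L$ is
Cartier along $Y_b \setminus \Delta$, with generator $\Omega$.

\begin{lemma}\label{lem:interior}
At every point $y \in \Gamma \setminus \Delta$, the surface $Y_b$ has exactly two
branches, which meet along a single branch of $\Gamma$.
\end{lemma}

\begin{proof}
We first show that $Z_b$ has no triple point over $y$. At such a point, there are
coordinates $x_1, x_2, x_3$ on $\cZ$ in which a local parameter $\tau$ at $b$ is equal to
$x_1 x_2 x_3$. Because $\pi$ is crepant,
\[
	\pi^{\ast} \Omega = u \, \frac{dx_1}{x_1} \wedge \frac{dx_2}{x_2}
\]
for some unit $u$. The integral of $\Omega$ over the torus $|x_1| = |x_2| = |x_3|$ in the
nearby fiber tends to $(2\pi i)^2 u(0) \neq 0$ as $\tau \to 0$. This is impossible, since
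the torus lies in $U_t$ and $H_2(U_t, \QQ) = 0$.

Let $Z_1$ be the component of $Z_b$ that dominates $Y_b$. The induced morphism
$(Z_1, B_1) \to (\Yt, \Gt + \Dt)$ is birational and crepant, and we have just seen that
$B_1$ has no node over $y$. Let $\yt \in \Gt$ be a point over $y$. By the connectedness
theorem, no component of $B_1$ is contracted to $\yt$, and so $(\Yt, \Gt)$ is plt at
$\yt$. Its log canonical class is Cartier there. By case (a) of \S\ref{scn:background},
both $\Yt$ and $\Gt$ are smooth at $\yt$.

The surface $Y_b$ is obtained from $\Yt$ by gluing along an involution of the
normalization of $\Gt$ \cite[\S5.1]{Kollar-sing}. If the involution moves $\yt$, we are
done. Otherwise $y$ is a pinch point of $Y_b$, and we rule this out by an argument in the
style of Siersma \cite{Siersma}. The total space $\cY$ is then a hypersurface near $y$, so
$\QQ_{\cY}[3]$ is perverse there. Its vanishing cycles form a perverse sheaf supported on
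$\Gamma$, whose stalk cohomology at $y$ in degree $-1$ is $H^1(M_y, \QQ)$. By perversity,
this space injects into the invariants of the local system on the punctured germ of
$\Gamma$ whose fiber is $H^1$ of the transversal Milnor fiber. That local system has rank
one. Its monodromy is $-1$, because a loop around $y$ exchanges the two sheets of $Y_b$.
Hence $b_1(M_y) = 0$ and $\varphi(y) \geq 1$, in contradiction with
Proposition~\ref{prop:euler}.
\end{proof}

\subsection{The boundary}

Let $S_i$ be the normalization of $\Delta_i$. By adjunction,
\[
	L|_{S_i} = K_{S_i/C} + \Theta_i,
\]
and the pair $(S_i, \Theta_i + S_{i,b})$ is log canonical. In particular, the fiber
$S_{i,b}$ is a reduced curve with at worst nodes. This holds for every $b$, so $\Theta_i$
has no vertical components. By our assumptions, it is a linear combination of sections,
with coefficients as in Proposition~\ref{prop:model}(iii). The finite morphism
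$\coprod_i S_{i,b} \to \Delta_b$ is birational, and therefore identifies the branches of
the two curves.

\begin{lemma}\label{lem:boundary}
Let $p$ be a smooth point of $S_{i,b}$, and let $y \in \Delta_b$ be its image.
\begin{enumerate}[label=(\roman*)]
\item At most one of the sections in $\Theta_i$ passes through $p$.
\item If $y \in \Gamma$, or if $\Delta_b$ has a second branch at $y$, then
$\Delta_i \cap \Delta_j$ contains a section through $y$, for some $j \neq i$.
\end{enumerate}
Consequently, $\Delta_b$ has at least two branches at every point of
$\Gamma \cap \Delta$.
\end{lemma}

\begin{proof}
The surface $S_i$ is smooth at $p$. Let $\theta$ be the sum of the coefficients of the
sections in $\Theta_i$ that pass through $p$. This is the coefficient of $p$ in
$\Theta_i|_{S_{i,b}}$, and so $\theta \leq 1$ by adjunction. As any two coefficients have
sum $> 1$, we get (i).

The branch of $\Delta_b$ defined by $p$ lifts to a branch of $\Dt$ through some point
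$\yt \in \Yt$. We can compute the different on this branch by restricting $L$ first to
$S_i$, or first to $\Yt$. The results are the same, because the two iterated residues
agree up to sign at the generic point. Under the hypothesis of (ii), the curve
$\Gt + \Dt$ has a second branch at $\yt$, and therefore $\theta = 1$. By (i), a section
with coefficient $1$ passes through $p$. By Proposition~\ref{prop:model}(iii), its image
lies in another component $\Delta_j$.

For the last assertion, choose a point $p \in S_{i,b}$ over the given point of
$\Gamma \cap \Delta$. If $p$ is a node, it provides two branches. If not, apply (ii).
\end{proof}

\subsection{Normality}

The two preceding lemmas say enough about the way $\Yt$ is glued to itself to produce a
double cover.

\begin{proposition}\label{prop:normal}
The surface $Y_b$ is normal.
\end{proposition}

\begin{proof}
Suppose that $\Gamma \neq \emptyset$. For $y \in Y_b$, consider the graph $G_y$ whose
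vertices are the points of $\nu^{-1}(y)$, and whose edges are the branches of $\Gamma$ at
$y$. The preimage of an edge consists of one or two branches of $\Gt$. The edge joins the
points through which these pass, and may be a loop. The graph is connected, because $Y_b$
satisfies Serre's condition $S_2$ and is therefore locally connected in codimension one.

We claim that $G_y$ is a tree. For $y \notin \Gamma$ it is a single vertex, and for
$y \in \Gamma \setminus \Delta$ the claim is Lemma~\ref{lem:interior}. Let
$y \in \Gamma \cap \Delta$, and let $v$ be the number of vertices. The curve $\Gt + \Dt$
has at most $2v$ branches over $y$. At least two of them belong to $\Dt$, by
Lemma~\ref{lem:boundary}, and so at most $2v - 2$ belong to $\Gt$. A spanning tree of
$G_y$ already accounts for $2v - 2$ branches of $\Gt$. There can thus be no further edges.

Now consider the sheaf of sets on $Y_b$, in the classical topology, whose sections over an
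open set $V$ are the locally constant functions $\nu^{-1}(V) \to \{\pm 1\}$ that take
opposite values at the two preimages of every normal crossing point of $Y_b$ in $V$. Its
stalk at $y$ is the set of proper $2$-colorings of the tree $G_y$. There are exactly two
of these, and they differ by a sign. The sheaf is therefore a $\ZZ/2$-torsor. It has no
global section, since $\Yt$ is connected and $\Gamma \neq \emptyset$. In other words, it
defines a connected \'etale double cover of $Y_b$.

The preimage in $\cY$ of a small disk around $b$ retracts onto $Y_b$, so the cover extends
over this preimage. The extended cover is proper and flat over the disk, and its central
fiber is reduced and connected. Hence the nearby fibers are connected as well. As $Y_t$ is
normal, we obtain a connected \'etale double cover of $U_t$. This contradicts
$H_1(U_t, \ZZ/2) = 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limits}}

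We know that $Y_b$ is irreducible and normal. For $y \notin \Delta$, the theorem of Greuel
and Steenbrink gives $\varphi(y) = 1 + b_2(M_y)$. Comparing this with
Proposition~\ref{prop:euler}, we see that $y \in Y_b^{\circ}$ and that $M_y$ is
$\QQ$-acyclic. In particular, $y$ is at worst a quotient singularity.

Let $y \in \Delta_b$. Again $y$ is at worst a quotient singularity, by
\S\ref{scn:background}, and so $\partial M_y$ is a rational homology sphere. The Milnor
fiber is a connected Stein surface with quotient singularities, hence a rational homology
manifold. Thus $H^1(M_y, \partial M_y; \QQ) \simeq H_3(M_y, \QQ) = 0$, which gives
$b_1(M_y) = 0$. The identity $\varphi(y) = 0$ now reads
\begin{equation}\label{eq:boundary}
	\chi(M_y \cap \Delta) = 1 + b_2(M_y).
\end{equation}

The curve $\Delta_b$ has at most two branches at $y$. If $y$ were the image of a node of
some $S_{i,b}$, then $M_y \cap \Delta$ would be an annulus, and \eqref{eq:boundary} would
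fail. So $M_y \cap \Delta$ is a union of one or two disks. In the second case the disks
meet, by Lemma~\ref{lem:boundary}(ii). In both cases $\chi(M_y \cap \Delta) \leq 1$, and
\eqref{eq:boundary} shows that $b_2(M_y) = 0$. This completes the proof of
Theorem~\ref{thm:limits}. \qed

\medskip

We record two further consequences for use in the next chapter.

\begin{proposition}\label{prop:constant}
For every $i$, the following holds:
\begin{enumerate}[label=(\roman*)]
\item One has $S_i \simeq \PP^1 \times C$, and $\Theta_i$ is supported on constant
sections.
\item The divisor $\Delta_i$ is $\QQ$-Cartier.
\end{enumerate}
\end{proposition}

\begin{proof}
We have just seen that the fibers of $S_i \to C$ have no nodes, so $S_i$ is a
$\PP^1$-bundle. There are at least three sections in $\Theta_i$, and they are pairwise
disjoint by Lemma~\ref{lem:boundary}(i). Three of them trivialize the bundle. The others
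are then given by non-surjective morphisms $C \to \PP^1$, which are constant. This proves
(i).

For (ii), let $V$ be a small disk around $b$, and put $\cY_V = f^{-1}(V)$. Since the
Milnor fibers are $\QQ$-acyclic, restriction gives isomorphisms
\[
	H^k(Y_b, \QQ) \simeq H^k(\cY_V, \QQ) \simeq H^k(Y_t, \QQ).
\]
In particular $b_1(Y_b) = 0$. As $Y_b$ has quotient singularities, we get
$H^1(Y_b, \shO_{Y_b}) = 0$. Because $\chi(\shO_{Y_b}) = \chi(\shO_{Y_t}) = 1$, we also get
$H^2(Y_b, \shO_{Y_b}) = 0$. The exponential sequence then shows that
$\Pic(\cY_V) \simeq H^2(\cY_V, \ZZ)$, and the same holds on each fiber.

Consequently, for some $m \geq 1$ there is a line bundle $N$ on $\cY_V$ that agrees with
$\shO(m\Delta_i)$ on every fiber over $V \setminus \{b\}$. The direct image of the
reflexive sheaf $N(-m\Delta_i)$ has rank one. A nonzero section vanishes only along
fibers, and the fibers are irreducible and reduced Cartier divisors. Thus
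$N(-m\Delta_i)$ is invertible, and $m\Delta_i$ is Cartier along $Y_b$.
\end{proof}

\section{Families of homology planes}

\subsection{Proof of Theorem~\ref{thm:rigid}}

We use two general results about families of pairs. The first is the invariance of log
plurigenera, which we state for surfaces.

\begin{theorem}[{\cite[Corollary~1.4]{HMX}}]\label{thm:HMX}
Let $(\cX, \cD) \to T$ be a projective log smooth family of surfaces with reduced
boundary over a smooth connected variety. If one fiber is of log general type, then so are
all fibers, and the fibers of the relative log canonical model are the log canonical
models of the pairs $(X_t, D_t)$.
\end{theorem}

The second is the ampleness of the CM line bundle on the moduli space of stable pairs,
restricted to a curve.

\begin{theorem}[{\cite{PX}; see also \cite{KP}}]\label{thm:CM}
Let $f \colon (\cY, \Delta) \to C$ be a stable family of surfaces over a smooth projective
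curve. If the fibers are not all isomorphic, then $(K_{\cY/C} + \Delta)^3 > 0$.
\end{theorem}

Let $(\cX, \cD) \to T$ be a log smooth family in which one $U_t$ is of log general type and
satisfies \eqref{eq:H}. By Theorem~\ref{thm:HMX} and \S\ref{scn:model}, the same is then
true for every $t$. Since any two points of $T$ lie in the image of a smooth connected
curve, we may assume that $T$ is a curve. By Theorem~\ref{thm:HMX} and stable reduction
\cite[Chapter~2]{Kollar-fam}, there is a stable family $f \colon (\cY, \Delta) \to C$, over
a finite cover of the smooth completion of $T$, whose fibers over $T$ are the log
canonical models of the pairs $(X_t, D_t)$. We may assume that it is as in
\S\ref{scn:setup}. In view of Proposition~\ref{prop:model}(i) and Theorem~\ref{thm:CM}, it
is enough to prove that $L^3 = 0$.

By Proposition~\ref{prop:constant}, the class $L|_{S_i} = K_{S_i/C} + \Theta_i$ is pulled
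back from $\PP^1$. Hence $L^2 \cdot \Delta_i = 0$ for every $i$, and \eqref{eq:divisor}
gives
\begin{equation}\label{eq:cube}
	L^3 = \deg A \cdot (L^2 \cdot Y_t).
\end{equation}

To compute $\deg A$, recall from Proposition~\ref{prop:model}(ii) that the boundary of the
general fiber is connected and reducible. We can therefore find a section $\sigma$ of $f$
that is contained in $\Delta_i \cap \Delta_j$ for some $i \neq j$. It lifts to a constant
section of $S_i$, and also to a constant section of $S_j$. In particular,
$L \cdot \sigma = 0$.

Let $k \neq i$. The pullback of the $\QQ$-Cartier divisor $\Delta_k$ to $S_i$ contains no
fiber, because $\Delta$ is smooth at the generic points of every $\Delta_b$. It is thus
supported on constant sections, and so $\Delta_k \cdot \sigma = 0$. The same computation on
$S_j$ gives $\Delta_i \cdot \sigma = 0$. Intersecting \eqref{eq:divisor} with $\sigma$, we
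find that $\deg A = 0$. Now \eqref{eq:cube} shows that $L^3 = 0$, as required. \qed

\subsection{Proof of Corollary~\ref{cor:finite}}

By Alexeev's theorem \cite{Alexeev}, the log surfaces $(Y,B)$ with $K_Y + B$ ample and
$(K_Y + B)^2$ fixed form a bounded family. They therefore all occur in a family of pairs
over a scheme of finite type over $\overline{\QQ}$. After stratifying the base, we may
assume that each stratum is smooth and connected, and that over each stratum the
complements $Y \setminus B$ are either all singular, or are the interiors of the fibers of
a log smooth projective family. If one of them is of log general type and satisfies
\eqref{eq:H}, then by Theorem~\ref{thm:rigid} it is isomorphic to all the others over the
same stratum. There are finitely many strata, and each has a point over $\overline{\QQ}$.
By Proposition~\ref{prop:model}(i), this proves (ii), as well as the finiteness for fixed
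volume in (i).

Next, let $(X,D)$ be an snc completion. The components of $D$ are rational curves that form
a basis of $H_2(X, \QQ)$, and they support the negative part of the Zariski decomposition
of $K_X + D$, again by Proposition~\ref{prop:model}(i). The weighted dual graph of $D$
therefore determines this decomposition. In particular, it determines the volume, which
gives the rest of (i). It also determines which components of $D$ are contracted on the
log canonical model.

Finally, suppose that $(X,D)$ is the minimal snc completion. Its versal deformation is
algebraizable, because $H^2(X, \shO_X) = 0$. The nearby pairs have the same weighted dual
graph, so they are again minimal snc completions of their interiors. By
Theorem~\ref{thm:rigid}, applied to curves through the origin of the versal base, they are
all isomorphic to $(X,D)$. On the other hand, a pair of log general type has a finite
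automorphism group. The versal base is thus \'etale over a Deligne--Mumford stack, and only
finitely many of its points can represent a given pair. Hence the base is
zero-dimensional, which is (iii). \qed

\end{document}
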